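\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\mfn}{\mathfrak n}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Real-time classical limit of the hot $\phi^4_3$ field]{A derivation of time-dependent correlation functions of the 2D cubic Klein--Gordon equation from the hot $\phi^4_3$ quantum field}
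\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the classical field approximation for the real-time dynamics of a relativistic quantum field at high temperature. The quantum model is the $\phi^4$ theory in $2+1$ dimensions on a spatial torus, with no ultraviolet cut-off. We prove that its thermal correlation functions, at any number of real times, converge to those of the Wick-ordered cubic Klein--Gordon flow with Gibbs initial data. The spectral function converges to the classical response function. The limiting coupling constant is arbitrary. To our knowledge, the approximation was previously supported only by perturbation theory. As Rout and Sohinger did for the quintic Schr\"odinger equation, we reduce the time-dependent problem to the equilibrium one. The field equation is recovered from an equilibrium sum rule.
\end{abstract}
\maketitle

\section{Introduction}
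\subsection{The general setup}
Space is the torus $\Lambda:=(\R/\Z)^2$. The constants $m,\lambda>0$ are fixed and arbitrary. We choose an orthonormal basis $(f_k)$ of $L^2(\Lambda;\R)$ made of sines and cosines, and write $(m^2-\Delta)f_k=E_kf_k$.

\subsubsection*{The classical model}
This is the Wick-ordered Klein--Gordon equation
\begin{equation}\label{NLKG}
\partial_t^2u+(m^2-\Delta)u+\lambda\,\wick{u^3}=0\,,
\end{equation}
with initial data drawn from its Gibbs measure.

\subsubsection*{The quantum model}
This is the real scalar field with formal Hamiltonian
\begin{equation}\label{H}
H_\eps=\int_\Lambda\dd x\,\Bigl(\frac12\pi^2+\frac12|\nabla\phi|^2+\frac{m^2}2\phi^2+\frac\lambda4\phi^4+\text{counterterms}\Bigr)\,,
\end{equation}
where $[\phi(x),\pi(y)]=\ii\eps\,\delta(x-y)$. The state is proportional to $\e^{-H_\eps}$, and the time evolution is generated by $H_\eps/\eps$. After dividing $\phi$ by $\sqrt\eps$, this is the $\phi^4_3$ theory with $\hbar=1$, temperature $T=1/\eps$ and coupling constant $\lambda/T$.

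The \emph{classical field approximation} asserts that the real-time correlations of \eqref{H} approach those of \eqref{NLKG} as $\eps\to0$. It is a standard way to compute dynamical quantities of hot quantum fields beyond perturbation theory, and it is applied to this model in \cite{Aar01,BSS10}. Our aim is to prove it.

\subsubsection*{Notation and conventions}
We take $\eps^{-1}\in\N$, so that the Euclidean torus below carries cubic lattices. Constants $C,c>0$ may depend on $m$ and $\lambda$, but not on $\eps$. For a random variable $Y$, we write $Y=O_*(\eps^a)$ if
\[
\|Y\|_{L^p}\le C_{p,\kappa}\,\eps^{a-\kappa}\qquad\text{for all }p<\infty,\ \kappa>0\,.
\]
For a random function, this notation refers to its supremum over the region under discussion.

A \emph{cylinder function} has the form $F(u)=F_0(u(\chi_1),\dots,u(\chi_l))$ with $\chi_i\in C^\infty(\Lambda;\R)$. We call it bounded, continuous, Lipschitz or $C_b^\infty$ if $F_0$ is. Its derivative in the direction $f_k$ is $\partial_kF$.

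\subsection{The Gibbs measure and the classical system}
Let $\nu_0$ be the Gaussian measure with covariance $(m^2-\Delta)^{-1}$. Let $P_N$ project onto frequencies at most $N$, and let $c_N=O(\log N)$ be the variance of $P_Nu(x)$ under $\nu_0$. Wick powers of $u$ refer to $\nu_0$. The $\Phi^4_2$ measure is
\[
\dd\nu:=\frac1z\exp\Bigl(-\frac\lambda4\int_\Lambda\wick{u^4}\Bigr)\dd\nu_0\,.
\]
The Gibbs measure $\mathbf P$ on data $(u_0,\dot u_0)$ is the product of $\nu$ and white noise. We put
\[
b_k:=E_k\,u(f_k)+\lambda\,\wick{u^3}(f_k)\,,\qquad q:=\E_\nu\int_\Lambda\wick{u^2}\,.
\]
We use the following known facts. See \cite{GJ87} for (i)--(ii) and \cite{OT20} for (iii).

\begin{proposition}\label{classical}
\begin{itemize}
\item[(i)] We have $\dd\nu/\dd\nu_0\in L^p(\nu_0)$ for all $p<\infty$. For some $\theta>0$,
\[
\bigl\|\wick{u^3}-(P_Nu)^3+3c_NP_Nu\bigr\|_{L^2(\nu;H^{-1})}\le CN^{-\theta}\,.
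\]
\item[(ii)] Integration by parts gives $\E_\nu[\partial_kF]=\E_\nu[Fb_k]$ for $C_b^\infty$ cylinder functions $F$, and $\E_\nu[b_k^2]=E_k+3\lambda q$.
\item[(iii)] Equation \eqref{NLKG} has a global flow, defined $\mathbf P$-almost surely, which preserves $\mathbf P$. The solution $u_t$ satisfies \eqref{NLKG} in Duhamel form.
\end{itemize}
\end{proposition}

\subsection{The quantum system}
The thermal field is defined through its Euclidean measure. With imaginary time $s\in\R/\Z$, the formal action is
\[
\int_0^1\dd s\int_\Lambda\dd x\,\Bigl(\frac1{2\eps^2}(\partial_s\phi)^2+\frac12|\nabla\phi|^2+\frac{m^2}2\phi^2+\frac\lambda4\phi^4\Bigr)\,.
\]
Set $z=(s,z')=(s,x/\eps)$ and $\Phi(z)=\phi(s,x)$. Then $\Phi$ is the usual $\Phi^4_3$ field, with mass $\eps m$, on the slab
\[
\Lambda_\eps:=(\R/\Z)\times(\R/\eps^{-1}\Z)^2\,,\qquad\text{with coupling constant}\quad g:=\lambda\eps^2\,.
\]

We fix the counterterms by means of the Langevin equation. Its auxiliary time is denoted by $r$. Let $\xi$ be white noise on $\R\times\Lambda_\eps$, and let $X$ be the stationary solution of $(\partial_r-\Delta+\eps^2m^2)X=\sqrt2\,\xi$. A subscript $\delta$ indicates mollification at scale $\delta$. Consider
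\begin{equation}\label{Langevin}
(\partial_r-\Delta+\eps^2m^2)\Phi=-g\Phi^3+\bigl(3gC^{(1)}_\delta-9g^2C^{(2)}_\delta\bigr)\Phi+\sqrt2\,\xi_\delta\,.
\end{equation}
Here $C^{(1)}_\delta:=\E X_\delta^2$ and $C^{(2)}_\delta:=2\int KQ_\delta^2$. As in \cite{Hai14}, $K$ is a fixed truncation of the heat kernel to a small ball, and $Q_\delta$ is the covariance of $\sqrt2K*\xi_\delta$.

\begin{proposition}\label{phi43}
As $\delta\to0$, the solutions of \eqref{Langevin} converge to a global Markov process with a unique invariant measure $\mu_\eps$. This measure is a limit of nearest-neighbour lattice $\phi^4$ measures. In particular, it is invariant under translations and under $s\mapsto-s$, it is reflection positive in $s$, and it obeys the infrared bound
\begin{equation}\label{IR}
\E_{\mu_\eps}\Bigl|\sqrt2\int_0^1\dd s\,\cos(2\pi ls)\,\phi(s,f_k)\Bigr|^2\le\Bigl(\frac{\eps}{2\pi l}\Bigr)^2\,,\qquad l\ge1\,.
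\end{equation}
\end{proposition}

This is the known construction of $\Phi^4_3$ at fixed $\eps$. See \cite{Hai14,MW20} for the dynamics, \cite{GH21,HM18} for the lattice limit, \cite{HS22} for uniqueness, and \cite{FSS76} for the infrared bound. The references are written for cubic tori, but the aspect ratio plays no role in them.

The field $\Phi$ differs from $X$ by a continuous function. Hence the sharp-time fields $\phi(s,\chi)=\int\dd x\,\phi(s,x)\chi(x)$ exist and are continuous in $s$. The reconstruction theorem of Klein and Landau \cite{KL81} then gives a von Neumann algebra $M_\eps$, a time evolution $\Psi^t_\eps$, and a faithful normal KMS state $\rho_\eps$. The algebra contains the bounded functions $F$ of the time-zero field $\phi(\chi):=\phi(0,\chi)$.

We describe this system in the noncommutative spaces $L^p(M_\eps)$ \cite{PX03}. As for Schatten classes, H\"older's inequality holds in these spaces and $\Tr$ is cyclic. There is a positive $d\in L^1(M_\eps)$, playing the role of the normalised operator $\e^{-H_\eps}$, such that
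\[
\rho_\eps(A)=\Tr(dA)\,,\qquad\Psi_\eps^tA=d^{-\ii t/\eps}A\,d^{\ii t/\eps}\,.
\]
The reconstruction theorem states that, for $0\le s_1\le\dots\le s_n\le1$,
\begin{equation}\label{FK}
\Tr\bigl(d^{s_1}F_1d^{s_2-s_1}F_2\cdots F_nd^{1-s_n}\bigr)=\E_{\mu_\eps}\prod_{j=1}^nF_j(\phi(s_j))\,.
\end{equation}

\begin{remark}
The constant $C^{(1)}_\delta$ exceeds its zero-temperature value by $\frac1{2\pi}\log\frac1\eps+O(1)$. Thus the mass in \eqref{H} is tuned to cancel the divergent thermal mass. This is the usual matching condition between the two theories.
\end{remark}

\subsection{Results}
\subsubsection{Time-independent result}
\begin{theorem}[Dimensional reduction]\label{static}
Let $\chi_1,\dots,\chi_l\in C^\infty(\Lambda;\R)$. As $\eps\to0$, the law of $(\phi(\chi_i))_i$ in the state $\rho_\eps$ converges, with all moments, to the law of $(u(\chi_i))_i$ under $\nu$.
\end{theorem}

\subsubsection{Time-dependent results}
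\begin{theorem}[Convergence of real-time correlations]\label{dynamic}
Let $F_1,\dots,F_n$ be bounded continuous cylinder functions. Locally uniformly in $(t_1,\dots,t_n)\in\R^n$,
\[
\lim_{\eps\to0}\rho_\eps\bigl(\Psi_\eps^{t_1}F_1\cdots\Psi_\eps^{t_n}F_n\bigr)=\E_{\mathbf P}\bigl[F_1(u_{t_1})\cdots F_n(u_{t_n})\bigr]\,.
\]
\end{theorem}

\begin{theorem}[Convergence of the spectral function]\label{spectral}
Fix $k,l$ and set $\mathcal C(t):=\E_{\mathbf P}[u_0(f_k)u_t(f_l)]$. Locally uniformly in $t$, as $\eps\to0$,
\[
\rho_\eps\bigl(\phi(f_k)\,\Psi^t_\eps\phi(f_l)\bigr)\to\mathcal C(t)\,,\qquad
\frac\ii\eps\,\rho_\eps\bigl([\Psi^t_\eps\phi(f_l),\phi(f_k)]\bigr)\to-\mathcal C'(t)\,.
\]
\end{theorem}

\begin{remark}
The second limit is the formula by which spectral functions are computed in \cite{Aar01,BSS10}. The theorems hold for all $m,\lambda>0$, and the ultraviolet cut-off is removed before $\eps\to0$. We obtain no rate of convergence. We do not treat infinite volume or three space dimensions.
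\end{remark}

\subsection{Previously known results}
Dimensional reduction at high temperature goes back to Ginsparg \cite{Gin80} and Appelquist and Pisarski \cite{AP81}. Its use for real-time quantities was proposed by Grigoriev and Rubakov \cite{GR88}. B\"odeker, McLerran and Smilga \cite{BMS95} pointed out that ultraviolet divergences can invalidate it, even when the equilibrium states match. For scalar fields, Aarts and Smit \cite{AS98} and Buchm\"uller and Jakov\'ac \cite{BJ98} justified it diagrammatically. We know of no nonperturbative proof for an interacting relativistic field without ultraviolet cut-off.

Rigorous classical limits of relativistic fields were obtained by Hepp \cite{Hep74}, Donald \cite{Don81}, and Ammari and Zerzeri \cite{AZ14}. These works concern coherent states, and the limiting equation is not renormalised. In the thermal problem, the limiting solutions are distributions of infinite energy.

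More is known for non-relativistic Bose gases. Gibbs measures were derived from quantum Gibbs states by Lewin, Nam and Rougerie \cite{LNR15,LNR21} and by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS17,FKSS22}. Time-dependent correlations in one dimension were treated in \cite{FKSS19}, and by Rout and Sohinger \cite{RS} for the focusing quintic equation. The closest result to ours is that of Nam, Zhu and Zhu \cite{NZZ26}, who derive the time-dependent correlations of the renormalised Hartree equation in two and three dimensions. In all of these works, the quantum Hamiltonian is an explicit operator on Fock space that conserves the particle number. The model \eqref{H} has neither property.

\subsection{Outline of proof}
Our problem is a relativistic analogue of the one in \cite{RS}, which builds on \cite{FKSS17,FKSS19}. There, the equilibrium problem is solved by a Duhamel expansion and Wick's theorem. A truncation makes the interaction bounded and allows the time-dependent problem to be reduced to the equilibrium one. The invariant measure supplies the bounds needed to compare flows.

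The truncation in \cite{RS} is in the conserved mass. Here we truncate the amplitude of the field. The cost of doing so is an equilibrium quantity, so it is the same at all times. Three further steps are needed.

First, the coupling constant on the slab is $g=\lambda\eps^2$. A first-order Duhamel expansion of \eqref{Langevin} therefore gives Theorem \ref{static}. It also bounds the two-point function at the first non-zero Matsubara frequency from below, with error $o(\eps^4)$.

Second, the quantum observables have a limit in an algebra with a trace. The lower bound and \eqref{IR} show that the acceleration of the limiting field has $L^2$ norm at most that of the classical force. Its projection onto the functions of the field is the classical force. The two are therefore equal. In this way we never have to define $\phi^3$ as a quantum operator.

Third, fields at different times are not known to commute in the limit. We prove uniqueness for the operator-valued equation by the truncation described above.

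The sum rules for the Duhamel two-point function are of the kind used in \cite{DLS78}. The limiting algebra is a version of Connes' asymptotic centraliser \cite{Con74}. The logarithmic Gronwall argument is in the spirit of Yudovich \cite{Yud63} and Bourgain \cite{Bou00}.

\subsection{Structure of the paper}
Section \ref{S2} contains the estimates for \eqref{Langevin}. In Section \ref{S3}, we prove Theorem \ref{static} and two refinements of it. Theorems \ref{dynamic} and \ref{spectral} are deduced from these refinements in Section \ref{S4}.

\section{Analysis of the Langevin equation \eqref{Langevin}}\label{S2}
We start $\Phi$ at $r=-5\eps^{-2}$ with law $\mu_\eps$, independently of $\xi$, and put $v:=\Phi-X$. Then $\Phi(r)$ has law $\mu_\eps$ at all later times, and the law of $(X,v)$ is invariant under translations of $\Lambda_\eps$. A bar denotes the average over $s$. Inner products $\langle\cdot,\cdot\rangle$ are normalised by $\langle1,1\rangle=1$. We set
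\[
\mcN(h):=\sum_{j=0}^3\binom3j\wick{X^j}\,h^{3-j}+\frac{m^2}\lambda h\,,
\]
\[
h_\sigma(r):=\e^{(r-\sigma)\Delta}v(\sigma)\,,\qquad I_\sigma G(r):=\int_\sigma^r\dd r'\,\e^{(r-r')\Delta}G(r')\,.
\]

\subsection{Local estimates}
Write $X=\sqrt2K*\xi+R$. The Gaussian field $R$ has variance $O(\log\frac1\eps)$, and its parabolic $C^{5/4}$ norm on a unit cube is $O_*(1)$. The Wick constants of $X$ and $\sqrt2K*\xi$ differ by a number $\vartheta=O(\log\frac1\eps)$.

We use two families of stochastic objects. One is the renormalised model of \cite[Section 10.5]{Hai14}. The other is the list of trees in \cite[Section 2]{MW20}. In the latter we absorb the mass term into the Wick constant, which changes $\vartheta$ by $m^2/(3\lambda)$.

Let $\Gamma\ge1$ be the least number such that each object of degree $j$ in the noise has norm at most $\Gamma^j$ on every unit cube of $[-5\eps^{-2}-2,4]\times\Lambda_\eps$. We count $R$ and $\vartheta$ among the objects, with degrees $1$ and $2$. The others are built locally from white noise, so their norms on one unit cube have moments bounded by powers of $\log\frac1\eps$. There are $O(\eps^{-4})$ cubes. Hence
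\begin{equation}\label{Gamma}
\Gamma=O_*(1)\,.
\end{equation}

The theorem of Moinat and Weber \cite[Theorem 2.1]{MW20} concerns the equation with coupling constant $1$. It bounds the difference between the solution and the linear solution, in the interior of a unit cylinder, by
\[
C\max\bigl(1,[\tau]^{1/(j(1/2-\kappa))}\bigr)\,.
\]
The maximum is over the trees $\tau$, with $[\tau]$ the norm and $j$ the degree of $\tau$, and $\kappa>0$ is small. The bound does not depend on boundary or initial values. We apply it to $\sqrt g\,\Phi$ and obtain
\begin{equation}\label{MW}
\sqrt g\,\|v(r)\|_\infty\le C(1+\sqrt g\,\Gamma)^3\,,\qquad-5\eps^{-2}+1\le r\le2\,.
\end{equation}

We also need the local solution theory, with its dependence on $g$.

\begin{lemma}\label{local}
For every $B>0$ there are $r_0\in(0,1]$ and $C$ such that the following hold for $-5\eps^{-2}+1\le\sigma\le1$. Norms without a subscript are suprema over $[\sigma,\sigma+r_0]\times\Lambda_\eps$.
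\begin{itemize}
\item[(i)] If $h^i=\e^{(\cdot-\sigma)\Delta}y_i$, then $\|I_\sigma(\wick{X^j}\,h^1\cdots h^{3-j})\|\le C\Gamma^j\prod_i\|y_i\|_\infty$.
\item[(ii)] Let $A:=\Gamma+\|v(\sigma)\|_\infty$ satisfy $gA^2\le B$. Let $v^\flat$ solve $(\partial_r-\Delta)v^\flat=-g(v^\flat)^3$ with $v^\flat(\sigma)=v(\sigma)$. Then
\[
\|v-v^\flat\|\le Cg\Gamma A^2\,,\qquad\|v-h_\sigma+gI_\sigma\mcN(h_\sigma)\|\le Cg^2A^5\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use the spaces $\mathcal D^{\gamma,\eta}$ of \cite[Section 6]{Hai14}, with $\gamma=9/8$. Divide the noise by $\Gamma$, so that the model has bounded norm. Let $\mathbf X$ be the symbol representing $\sqrt2K*\xi/\Gamma$ plus the Taylor lift of $R/\Gamma$. Put $\zeta:=\Gamma/A\le1$ and $g':=gA^2$. By the construction in \cite[Sections 9--10]{Hai14}, $v/A$ is the reconstruction of the solution of
\[
V=H-g'\,\mathcal P\mathbf 1_{r>\sigma}F(V)\,,
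\]
where
\[
F(V):=(\zeta\mathbf X+V)^3-\frac{3\vartheta}{A^2}(\zeta\mathbf X+V)+\frac{m^2}{\lambda A^2}V\,.
\]
Here $\mathcal P$ lifts convolution with the heat kernel, and $H$ lifts $h_\sigma/A$. Since $\|v(\sigma)/A\|_\infty\le1$, the norm of $H$ in $\mathcal D^{\gamma,0}$ is bounded.

The unknown $V$ takes values in a sector of regularity $0$. By the product estimate \cite[Proposition 6.12]{Hai14}, each term of $F(V)$ is a modelled distribution of positive order. Its regularity and its singularity exponent are at least $-\frac32-3\kappa>-2$. By the Schauder estimate \cite[Theorem 7.1]{Hai14}, each term of $\mathcal P\mathbf 1_{r>\sigma}F$ is then a multilinear map on $\mathcal D^{\gamma,0}$ of norm at most $Cr_0^c$. These estimates are local, and the heat kernel has Gaussian decay. The constants therefore do not depend on the periods of $\Lambda_\eps$. Reconstruction maps this subspace of $\mathcal D^{\gamma,0}$ boundedly into $L^\infty$. This gives (i), by homogeneity.

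If $r_0$ is small in terms of $B$, the fixed point map is a contraction on a ball of fixed radius. Thus $V=H+O(g')$, and one more iteration gives
\[
V=H-g'\,\mathcal P\mathbf 1_{r>\sigma}F(H)+O(g'^2)\,.
\]
The reconstruction of $F(H)$ is $A^{-3}\mcN(h_\sigma)$. Moreover, $F(V)-V^3=O(\zeta)$. Hence $V$ is within $O(g'\zeta)$ of the fixed point for the nonlinearity $V^3$, which is the Taylor lift of $v^\flat/A$. We reconstruct and multiply by $A$ to obtain (ii).
\end{proof}

\subsection{A priori bounds}
By \eqref{MW}, there is a constant $B$ such that $gA^2\le B$ for all $\sigma$ on the event $\mathcal G:=\{g\Gamma^2\le1\}$. We fix the corresponding $r_0$. We also fix $L\in r_0\N$ with $\eps^{-1/2}\le L\le\eps^{-1/2}+1$.

\begin{lemma}\label{apriori}
The following hold uniformly for $-3\eps^{-2}\le\sigma\le r\le1$.
\begin{itemize}
\item[(i)] $v=O_*(1)$.
\item[(ii)] $v=h_\sigma-gI_\sigma\mcN(h_\sigma)+O_*(\eps^4)$ if $r-\sigma\le r_0$.
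\item[(iii)] $v=h_\sigma+O_*(\eps^{3/2})$ if $r-\sigma\le3L$.
\item[(iv)] If $r-\sigma\ge L/2$, each derivative of $h_\sigma$ of positive order is $O_*(\eps^{1/4})$. Moreover, $h_\sigma-\bar h_\sigma$ and its derivatives are $O_*(\eps^a)$ for every $a$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Gamma}, the complement of $\mathcal G$ has probability $O(\eps^a)$ for every $a$. By \eqref{MW} and Lemma \ref{local} (i), all quantities in (i)--(iii) are bounded by a power of $\Gamma/\eps$. We may therefore work on $\mathcal G$.

Let $a_j:=\|v(-4\eps^{-2}+jr_0)\|_\infty$. By the maximum principle, a solution $v^\flat$ of initial size $a_j$ has size at most $a_j(1+2gr_0a_j^2)^{-1/2}$ after time $r_0$. Since $ga_j^2\le B$, Lemma \ref{local} (ii) gives
\[
a_{j+1}\le a_j-cga_j^3+Cg\Gamma(\Gamma+a_j)^2\,.
\]
Take $C_1$ large. If $a_j\ge C_1\Gamma$, then $a_{j+1}\le a_j(1-cga_j^2/2)$, and so $a_{j+1}^{-2}\ge a_j^{-2}+cg$. If $a_j<C_1\Gamma$, then $a_{j+1}\le C_2\Gamma$. By induction,
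\[
a_j\le\max\bigl(C_2\Gamma,(cgj)^{-1/2}\bigr)\,.
\]
This is at most $C\Gamma$ once $jr_0\ge\eps^{-2}/2$. Lemma \ref{local} (ii) covers the intermediate times. This proves (i), and (ii) follows from the same lemma.

By (ii) and Lemma \ref{local} (i), $v$ departs from the heat flow by $O_*(\eps^2)$ in each step of length $r_0$. The heat flow is a contraction on $L^\infty$, so summing over $O(L)$ steps gives (iii). Finally, (iv) follows from (i), the derivative bounds for the heat kernel, and the spectral gap of $-\partial_s^2$ on $\R/\Z$.
\end{proof}

\section{The time-independent problem. Proof of Theorem \ref{static}}\label{S3}
\subsection{The effective equation in two dimensions}
Let $\psi$ be a smooth function of $(r,z)$ with integral $1$, supported in the ball of radius $r_0/4$. Define
\[
w:=\overline{\psi*v}\,,\qquad Z_j:=\overline{\psi*\wick{X^j}}\,.
\]
In this subsection, statements about functions of $(r,z')$ are made in the \emph{macroscopic variables} $(\varrho,x)=(\eps^2r,\eps z')\in[-2,0]\times\Lambda$. In these variables, $\bar X$ is the stationary solution of $(\partial_\varrho-\Delta+m^2)\bar X=\sqrt2\,\xi^{(2)}$, where $\xi^{(2)}$ is white noise on $\R\times\Lambda$. Its law does not depend on $\eps$.

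\begin{lemma}\label{effective}
We have $v=w+O_*(\eps^{1/4})$ and, pointwise,
\begin{equation}\label{2D}
(\partial_\varrho-\Delta+m^2)w=-\lambda\bigl(w^3+3Z_1w^2+3Z_2w+Z_3\bigr)+O_*(\eps^{1/4})\,.
\end{equation}
For $\alpha\in(0,1)$, all moments of $\|Z_j-\wick{\bar X^j}\|_{C([-2,0];C^{-\alpha})}$ tend to zero.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{apriori} (iii)--(iv).

For the second, we work in the original variables. Fix $(r,z)$ and let $\sigma=r-r_0/2$. Convolving Lemma \ref{apriori} (ii) with $(\partial_r-\Delta)\psi$ gives
\[
(\partial_r-\Delta)(\psi*v)=-g\,\psi*\mcN(h_\sigma)+O_*(\eps^4)\qquad\text{at }(r,z)\,.
\]
The convolution involves only times at least $\sigma+r_0/4$. At such times, $h_\sigma-h_{\sigma-L}$ and its derivatives are $O_*(\eps^{3/2})$, by Lemma \ref{apriori} (iii) and smoothing by the heat flow. By Lemma \ref{apriori} (iv), $h_\sigma$ therefore differs from the constant $w(r,z')$ by $O_*(\eps^{1/4})$ in $C^2$ on the relevant ball. The pairing of $\wick{X^j}$ with a function supported in this ball is at most $C\Gamma^j$ times the $C^2$ norm of that function. Hence we may replace $h_\sigma$ by $w(r,z')$. We average over $s$ and divide by $\eps^2$ to obtain \eqref{2D}.

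For the last claim, note that $\bar X$ and $X-\bar X$ are independent. The covariance of $X$ is
\[
Q(r,z)=\int_{|r|}^\infty\dd r'\,\e^{-\eps^2m^2r'}\,\e^{r'\Delta}(z)\,,
\]
and that of $\wick{X^j}-\wick{\bar X^j}$ is $j!(Q^j-\bar Q^j)$. Let $|\cdot|_{\mathrm p}$ be the parabolic distance to the origin, and let $\ell:=\log_+(1/|(r,z')|_{\mathrm p})$. The heat kernel bounds give
\[
|\bar Q|\le C\Bigl(\log\frac1\eps+\ell\Bigr)\,,\qquad|Q-\bar Q|\le C\e^{-c(|r|+|z'|)}\bigl(|(r,z)|_{\mathrm p}^{-1}+\ell\bigr)\,.
\]
The third powers of these singularities are integrable. Thus $Y_j:=Z_j-\psi*\wick{\bar X^j}$ has equal-time covariance at most $C\log^2(1/\eps)\,\e^{-c|x|/\eps}$. The same holds for its derivatives in $(r,z')$.

By hypercontractivity and Sobolev embedding on each unit cube, we get $Y_j=O_*(1)$. In the same way, the Littlewood--Paley block of $Y_j$ at macroscopic frequency $2^i\le\eps^{-1}$ is $O_*(2^i\eps)$. Hence $\|Y_j\|_{C^{-\alpha}}=O_*(\eps^\alpha)$, uniformly in time. Finally, $\psi$ is an approximate identity in the macroscopic variables, so $\psi*\wick{\bar X^j}-\wick{\bar X^j}$ tends to zero in the stated sense.
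\end{proof}

We recall the following facts about the dynamical $\Phi^4_2$ model from \cite{DPD03,TW18}. Let $0<\alpha<\beta$ be small, and consider \eqref{2D} without the error term.
\begin{itemize}
\item[(a)] For any $Z\in C([0,2];C^{-\alpha})^3$ and any initial value in $C^{-\alpha}$, there is a unique solution. It lies in $C((0,2];C^\beta)$ and depends continuously on these data.
\item[(b)] At times in $[1,2]$, we have $\|w\|_{C^\beta}\le C(1+\|Z\|)^C$, whatever the initial value.
\item[(c)] If $Z_j=\wick{\bar X^j}$, then $\bar X+w$ is a Markov process whose only invariant measure is $\nu$.
\end{itemize}

\begin{lemma}\label{limit2D}
The norm of $w$ in $C([-1,0];C^\beta)$ has moments bounded uniformly in $\eps$. The field $\bar X(0)+w(0)$ converges in law to $\nu$. If $\varrho_\eps\le0$ tends to zero, then
\begin{equation}\label{qlimit}
\E\bigl\langle2\bar X(\varrho_\eps)+w(\varrho_\eps),w(\varrho_\eps)\bigr\rangle\to q\,.
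\end{equation}
\end{lemma}

\begin{proof}
Absorb the error in \eqref{2D} into $Z_3$. The moment bounds then follow from (b) and Lemma \ref{effective}.

Along a subsequence, $(w(-1),Z)$ converges in law. By (a), $w$ converges in law in $C((-1,0];C^\beta)$ to the solution $w^0$ driven by the Wick powers of $\bar X$. Since $w-\bar v\to0$, the pair $(\bar X(-1),w^0(-1))$ is independent of the noise after time $-1$. For the same reason, the law of $u:=\bar X+w^0$ at any time in $[-1,0]$ is the limit of the laws of $\bar\Phi$. It does not depend on the time, so it equals $\nu$ by (c).

Finally, $\wick{u^2}=\wick{\bar X^2}+2\bar Xw^0+(w^0)^2$, and $\wick{\bar X^2}$ has mean zero. Together with the moment bounds, this gives \eqref{qlimit}. The limits do not depend on the subsequence.
\end{proof}

\subsection{Proof of Theorem \ref{static}}
We prove a stronger statement, which also describes the fluctuations in imaginary time. Let $Y$ be the centred Gaussian field with covariance
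\[
\E\,Y(s,\chi)Y(s',\chi')=\langle\chi,\chi'\rangle\sum_{l\ne0}\frac{\e^{2\pi\ii l(s-s')}}{(2\pi l)^2}\,.
\]
Its increments over intervals $J,J'\subset[0,1]$ have covariance
\begin{equation}\label{loop}
\langle\chi,\chi'\rangle\bigl(|J\cap J'|-|J||J'|\bigr)\,.
\end{equation}

\begin{proposition}\label{fluct}
Under $\mu_\eps$, write $\phi(s,\chi)=\bar\phi(\chi)+\eps Y_\eps(s,\chi)$. All moments of $\bar\phi(\chi)$ and $Y_\eps(s,\chi)$ are bounded uniformly in $\eps$ and $s$. The finite-dimensional distributions of $(\bar\phi,Y_\eps)$ converge to those of $(u,Y)$, where $u$ has law $\nu$ and is independent of $Y$.
\end{proposition}

\begin{proof}
Realise $\phi$ as $\Phi(0)$. The claims about $\bar\phi$ follow from Lemmas \ref{effective} and \ref{limit2D}. By Lemma \ref{apriori} (iii)--(iv), we have $v(0)=\bar h_{-L}(0)+O_*(\eps^{3/2})$. Hence
\[
Y_\eps=\eps^{-1}(X-\bar X)(0)+O_*(\eps^{1/2})\,.
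\]
The mode $(l,k)$ of the Gaussian term has variance $((2\pi l)^2+\eps^2E_k)^{-1}$ for $l\ne0$. This gives the moment bounds and the convergence of $Y_\eps$.

Up to an error of order $\e^{-L}$, the Gaussian term is a function of $\xi-\bar\xi$ restricted to $[-L,0]$. That noise is independent of $\bar X(0)+\bar h_{-L}(0)$. The limits are therefore independent.
\end{proof}

Theorem \ref{static} follows by taking $s=0$.

\subsection{The first Matsubara frequency}
Put $\Omega:=2\pi/\eps$. For a function $F$ of the time-zero field, let
\[
F^{\mathrm c}:=\sqrt2\int_0^1\dd s\,\cos(2\pi s)\,F(\phi(s))\,.
\]
We abbreviate $\phi_k:=\phi(f_k)$.

\begin{proposition}\label{Matsubara}
For each $k$, as $\eps\to0$,
\[
\E_{\mu_\eps}(\phi_k^{\mathrm c})^2\ge\Omega^{-2}-\Omega^{-4}\bigl(E_k+3\lambda q+o(1)\bigr)\,.
\]
\end{proposition}

\begin{proof}
We work in the original variables. Let $e(z):=\sqrt2\cos(2\pi s)f_k(\eps z')$ and $a:=4\pi^2+\eps^2E_k$. Then $-\Delta e=a_0e$ with $a_0:=a-\eps^2m^2$. Write $\phi_k^{\mathrm c}=X_e+v_e$, where $X_e:=\langle X(0),e\rangle$ and $v_e:=\langle v(0),e\rangle$. We have
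\begin{equation}\label{lower}
\E(\phi_k^{\mathrm c})^2\ge\E X_e^2+2\E X_ev_e\,,\qquad\E X_e^2=\frac{\eps^2}a=\frac1{\Omega^2+E_k}\,.
\end{equation}

Let $h:=h_{-2L}$. Apply Lemma \ref{apriori} (ii) on the consecutive intervals $[\sigma,\sigma+r_0]$ that make up $[-L,0]$. By Lemmas \ref{apriori} (iii) and \ref{local} (i), replacing $h_\sigma$ by $h$ in $gI_\sigma\mcN(h_\sigma)$ costs $O_*(\eps^{7/2})$. The errors are summed with the weights $\e^{a_0(\sigma+r_0)}$, and the initial value at $-L$ carries the weight $\e^{-a_0L}$. Thus
\[
v_e=-g\int_{-L}^0\dd r\,\e^{a_0r}\langle\mcN(h)(r),e\rangle+O_*(\eps^{7/2})\,.
\]
Since $X_e=O_*(\eps)$, the error contributes $o(\eps^4)$ to $\E X_ev_e$.

Let $X_e'$ be the part of $X_e$ generated by the noise after time $-2L$. Then $X_e-X_e'$ is of order $\e^{-L}$, and for $r\in[-L,0]$,
\[
\E\,X_e'X(r,z)=\frac{\eps^2}a\bigl(\e^{ar}+O(\e^{-L})\bigr)e(z)\,.
\]
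The function $h$ is independent of the noise after time $-2L$. Wick's theorem, applied to that noise, gives
\[
\E\,X_e'\,\mcN(h)(r,z)=3q_\eps(r)\,\E\,X_e'X(r,z)\,,\qquad q_\eps(r):=\E\langle2X(r)+h(r),h(r)\rangle\,.
\]
Here we used translation invariance in $z$.

By Lemma \ref{apriori} (iii)--(iv), we have $h(r)-w(r)=O_*(\eps^{1/4})$ in $C^1(\Lambda_\eps)$ for $r\in[-L,0]$. Also, $X(r)=O_*(1)$ in $C^{-3/4}(\Lambda_\eps)$. We may therefore replace $h$ by $w$ in $q_\eps$, and \eqref{qlimit} shows that $q_\eps\to q$ uniformly on $[-L,0]$. Hence
\[
2\E X_ev_e=-\frac{6g\eps^2q}{a(a+a_0)}+o(\eps^4)=-3\lambda q\,\Omega^{-4}+o(\eps^4)\,.
\]
We insert this in \eqref{lower}.
\end{proof}

\section{The time-dependent problem. Proofs of Theorems \ref{dynamic} and \ref{spectral}}\label{S4}
\subsection{Basic estimates}
In this subsection, $\|\cdot\|_p$ is the norm of $L^p(M_\eps)$. We have $\|d^a\|_{1/a}=1$. The evolution $\Psi^t_\eps$ acts isometrically on each $L^p(M_\eps)$ and fixes the powers of $d$. For even $p$, \eqref{FK} and H\"older's inequality give
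\begin{equation}\label{Lp}
\|Fd^{1/p}\|_p^p=\Tr\bigl((d^{2/p}|F|^2)^{p/2}\bigr)\le\E_{\mu_\eps}|F|^p\,.
\end{equation}
This defines $Fd^{1/p}$ and $d^{1/p}F$ for $F\in L^p(\mu_\eps)$ by continuity. Formula \eqref{FK} extends to traces of products of $p$ such factors.

\begin{lemma}\label{interpolation}
For $a\in(0,\frac14]$ there is $\theta>0$ such that every $x=\pm x^*\in L^{1/a}(M_\eps)$ satisfies
\[
\|xd^a+d^ax\|_{1/(2a)}\le2\|x\|_{1/a}^{1-\theta}\,\|xd^{1/2-a}\|_2^\theta\,.
\]
\end{lemma}

\begin{proof}
Let $c(b):=\|xd^b\|_{1/(a+b)}$ for $0\le b\le\frac12-a$. By H\"older's inequality, $c$ is non-increasing, and
\[
c(b/2)^2=\|xd^bx^*\|_{1/(2a+b)}\le c(b)\,c(0)\,.
\]
Iterating from $b=\frac12-a$, we get $c(a)\le c(0)^{1-\theta}c(\frac12-a)^\theta$ for any $\theta=2^{-j}\le2a$. The term $d^ax$ is handled by taking adjoints.
\end{proof}

Let $\mathfrak B$ be the set of norm-bounded families $y=(y_\eps)$, with $y_\eps\in M_\eps$, such that
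\[
\lim_{\eps\to0}\|[d^a,y_\eps]\|_{1/a}=0\qquad\text{for all }a\in(0,\tfrac12]\,.
\]
It is a $*$-algebra. It is stable under $\Psi_\eps^{t_\eps}$ for any choice of times $t_\eps$.

\begin{lemma}\label{central}
Every bounded continuous cylinder function belongs to $\mathfrak B$.
\end{lemma}

\begin{proof}
We may assume that $F$ is real. Let $k(s):=\E F(\phi(0))F(\phi(s))$ and $x:=[d^a,F]$, with $a\le\frac14$. Then $\|x\|_{1/a}\le2\|F\|_\infty$. By \eqref{FK} and Proposition \ref{fluct},
\[
\|xd^{1/2-a}\|_2^2=k(2a)-2k(a)+k(0)\to0\,.
\]
Since $[d^{2a},F]=xd^a+d^ax$, Lemma \ref{interpolation} gives the claim.
\end{proof}

Let $F,G$ be real square-integrable functions of the time-zero field. The spectral theorem on $L^2(M_\eps)$ gives a measure $\mfm_{F,G}$ such that
\begin{equation}\label{m}
\rho_\eps(F\,\Psi^t_\eps G)=\int\e^{\ii t\omega}\dd\mfm_{F,G}\,,\qquad\E F(\phi(0))G(\phi(s))=\int\e^{-s\eps\omega}\dd\mfm_{F,G}
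\end{equation}
for $t\in\R$ and $s\in[0,1]$. Define
\[
\dd\mfn_{F,G}:=\frac{1-\e^{-\eps\omega}}{\eps\omega}\,\dd\mfm_{F,G}\,,\qquad\Theta(\omega):=\frac{\omega^2\Omega^2}{\omega^2+\Omega^2}\,.
\]
We write $\mfm_F,\mfn_F$ for the positive measures obtained when $G=F$.

\begin{lemma}[Sum rules]\label{sumrules}
\begin{itemize}
\item[(i)] If $F$ is a real Lipschitz cylinder function, then $\int\min(\omega^2,\eps^{-2})\,\dd\mfm_F\le C_F$.
\item[(ii)] We have $\int\omega^2\dd\mfn_{\phi_k}\le1$ and $\limsup_{\eps\to0}\int\omega^2\Theta\,\dd\mfn_{\phi_k}\le\E_\nu[b_k^2]$.
\item[(iii)] If $F$ is a real $C_b^\infty$ cylinder function, then $\int\Theta\,\dd\mfn_F\le C_F$ and $\int\Theta\,\dd\mfn_{F,\phi_k}\to\E_\nu[Fb_k]$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{m} and Proposition \ref{fluct},
\[
\int(1-\e^{-\eps\omega/2})^2\dd\mfm_F=\E|F(\phi(\tfrac12))-F(\phi(0))|^2\le C_F\,\eps^2\,.
\]
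This gives (i).

We integrate the second identity in \eqref{m} against $\cos(2\pi s)$ and use translation invariance in $s$. The result is
\begin{equation}\label{cos}
\Omega^2\,\E F^{\mathrm c}G^{\mathrm c}=\int\Theta\,\dd\mfn_{F,G}\,.
\end{equation}
The same computation with $\cos(2\pi ls)$ turns \eqref{IR} into
\[
\int\frac{\omega^2l^2\Omega^2}{\omega^2+l^2\Omega^2}\,\dd\mfn_{\phi_k}\le1\,.
\]
Letting $l\to\infty$ gives the first part of (ii). Since $\omega^2\Theta=\Omega^2(\omega^2-\Theta)$, it follows that
\[
\int\omega^2\Theta\,\dd\mfn_{\phi_k}\le\Omega^2\bigl(1-\Omega^2\,\E(\phi_k^{\mathrm c})^2\bigr)\,.
\]
The second part of (ii) now follows from Propositions \ref{Matsubara} and \ref{classical} (ii).

For (iii), Taylor's formula gives, in $L^2(\mu_\eps)$,
\[
F^{\mathrm c}=\sum_i(\partial_iF_0)(\bar\phi)\,\phi(\chi_i)^{\mathrm c}+O(\eps^2)\,.
\]
By Proposition \ref{fluct}, $\Omega F^{\mathrm c}$ is bounded in $L^2$, and $\Omega^2\E F^{\mathrm c}\phi_k^{\mathrm c}\to\E_\nu[\partial_kF]$. We conclude by \eqref{cos} and Proposition \ref{classical} (ii).
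\end{proof}

\subsection{The limiting algebra and the field equation}
Fix a free ultrafilter $\mathcal U$ on the values of $\eps$. For $y\in\mathfrak B$, put $\tr(y):=\lim_{\mathcal U}\rho_\eps(y_\eps)$. This state is tracial, because
\[
\|[d,y_\eps]\|_1\le2\|[d^{1/2},y_\eps]\|_2\to0\,.
\]
Its GNS representation generates a von Neumann algebra $\mcM$ with a faithful normal tracial state $\tr$.

By Lemma \ref{central} and Theorem \ref{static}, the map $F\mapsto(\Psi^t_\eps F)_\eps$ is a $*$-homomorphism that carries $\E_\nu$ to $\tr$. It extends to a normal embedding
\[
j_t:L^\infty(\nu)\to\mcM\,,
\]
and to isometries $L^p(\nu)\to L^p(\mcM)$. We set $\varphi_k(t):=j_t(u(f_k))$.

Let $F,G$ be real Lipschitz cylinder functions. The measures $\mfm_{F,G}$ are tight, by Lemma \ref{sumrules} (i) and the Cauchy--Schwarz inequality. They converge weakly along $\mathcal U$ to a measure $\mfm^0_{F,G}$, and
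\begin{equation}\label{m0}
\tr\bigl(j_t(F)j_{t'}(G)\bigr)=\int\e^{\ii(t'-t)\omega}\dd\mfm^0_{F,G}\,.
\end{equation}
For unbounded $F,G$, this follows by truncation and the moment bounds of Theorem \ref{static}. The measures $\mfn_{F,G}$ converge vaguely to the same limit. By density, $t\mapsto j_t(F)$ is continuous in $L^2(\mcM)$ for all $F\in L^2(\nu)$.

\begin{proposition}[The field equation]\label{equation}
The map $t\mapsto\varphi_k(t)\in L^2(\mcM)$ is of class $C^2$, and $\ddot\varphi_k(t)=-j_t(b_k)$.
\end{proposition}

\begin{proof}
Since $\Theta\to\omega^2$ locally uniformly, Lemma \ref{sumrules} (ii) gives $\int\omega^4\dd\mfm^0_{\phi_k}\le\E_\nu[b_k^2]$. By \eqref{m0}, $\varphi_k$ is $C^2$ and
\begin{equation}\label{acc}
\|\ddot\varphi_k(t)\|_2^2\le\E_\nu[b_k^2]\,.
\end{equation}

Let $F$ be a real $C_b^\infty$ cylinder function. By Lemma \ref{sumrules} (ii)--(iii), for small $\eps$,
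\[
\int_{|\omega|>R}\Theta\,\dd|\mfn_{F,\phi_k}|\le\Bigl(\int\Theta\,\dd\mfn_F\Bigr)^{1/2}\Bigl(\frac1{R^2}\int\omega^2\Theta\,\dd\mfn_{\phi_k}\Bigr)^{1/2}\le\frac CR\,.
\]
We can therefore pass to the limit in Lemma \ref{sumrules} (iii), and obtain
\[
\tr\bigl(j_t(F)\ddot\varphi_k(t)\bigr)=-\int\omega^2\dd\mfm^0_{F,\phi_k}=-\E_\nu[Fb_k]\,.
\]
By density, the outer equality holds for $F=b_k$. Together with \eqref{acc}, this gives
\[
\|\ddot\varphi_k(t)+j_t(b_k)\|_2^2=\|\ddot\varphi_k(t)\|_2^2-\E_\nu[b_k^2]\le0\,.\qedhere
\]
\end{proof}

\subsection{The initial data}
\begin{proposition}\label{data}
The operators $\varphi_k(0)$ and $\pi_k:=\dot\varphi_k(0)$ all commute. Their joint law under $\tr$ is that of $(u_0(f_k),\dot u_0(f_k))_k$ under $\mathbf P$.
\end{proposition}

\begin{proof}
We compute the trace of a word $y_1\cdots y_p$ in which each letter is either some $\pi_k$ or some $j_0(F)$, with $F$ a bounded continuous cylinder function. Adding a letter $1$ if necessary, we assume that $p$ is even. Put $a:=1/p$. Let $\mathcal E$ be the $\mathbf P$-expectation of the corresponding product of the variables $\dot u_0(f_k)$ and $F(u_0)$.

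\textbf{Step 1. Differences in imaginary time.} Define the self-adjoint element
\[
D_a(\phi_k):=\frac{d^a\phi_k-\phi_kd^a}{\ii\eps a}\in L^p(M_\eps)\,.
\]
Let $x_i:=D_a(\phi_k)$ if $y_i=\pi_k$, and $x_i:=Fd^a$ if $y_i=j_0(F)$. By \eqref{FK}, $\Tr(x_1\cdots x_p)$ is the expectation of a product under $\mu_\eps$. In this product, a letter $\pi_k$ in position $i$ contributes the factor
\[
\frac{Y_\eps(ia,f_k)-Y_\eps((i-1)a,f_k)}{\ii a}\,.
\]
Different positions give intervals with disjoint interiors. By \eqref{loop}, the limiting covariance of two such factors, with indices $k$ and $l$, is $-a^2\delta_{kl}/(\ii a)^2=\delta_{kl}$. This is the covariance of white noise. Proposition \ref{fluct} and Wick's theorem now give
\begin{equation}\label{word}
\Tr(x_1\cdots x_p)\to\mathcal E\,.
\end{equation}
In particular, $\|D_{1/p}(\phi_k)\|_p$ is bounded as $\eps\to0$, for every even $p$.

\textbf{Step 2. Averaging in real time.} Let $\mcS_\delta:=\delta^{-1}\int_0^\delta\dd t\,\Psi^t_\eps$. Put $b:=a/2$ and $x:=(1-\mcS_\delta)D_b(\phi_k)$. Then $\|x\|_{1/b}\le C$ by Step 1, and
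\[
xd^b+d^bx=2(1-\mcS_\delta)D_a(\phi_k)\,.
\]
By the spectral theorem,
\begin{align*}
\|xd^{1/2-b}\|_2^2&\le C\int\min(1,\delta^2\omega^2)\Bigl(\frac{1-\e^{-b\eps\omega}}{\eps b}\Bigr)^2\dd\mfm_{\phi_k}\\
&\le C\int\min(1,\delta^2\omega^2)\,\omega^2\,\dd\mfn_{\phi_k}\le C\delta^2\int\omega^2\Theta\,\dd\mfn_{\phi_k}\,.
\end{align*}
The second inequality uses $b\le\frac12$, and the third holds once $\Omega\ge1/\delta$. Lemmas \ref{interpolation} and \ref{sumrules} (ii) give
\begin{equation}\label{smooth}
\limsup_{\eps\to0}\|(1-\mcS_\delta)D_a(\phi_k)\|_p\le C\delta^\theta\,.
\end{equation}

\textbf{Step 3. Differences in real time.} For bounded $G$, the map $\zeta\mapsto d^\zeta Gd^{a-\zeta}\in L^p(M_\eps)$ is continuous for $0\le\operatorname{Re}\zeta\le a$ and analytic inside. Cauchy's theorem on the rectangle with vertices $0$, $a$, $a-\ii\delta/\eps$, $-\ii\delta/\eps$ gives
\[
\mcS_\delta D_a(G)=\frac1a\int_0^a\dd s\;d^s\,\frac{\Psi^\delta_\eps G-G}\delta\,d^{a-s}\,.
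\]
One of $s$ and $a-s$ is at least $a/2$. Hence \eqref{Lp} implies that
\[
\|\mcS_\delta D_a(G)\|_p\le2\delta^{-1}\|G\|_{L^{2p}(\mu_\eps)}\,.
\]
For fixed $\delta$, we can therefore replace $\phi_k$ by a bounded continuous truncation $G$, with an error that is small uniformly in $\eps$. For such $G$, Lemma \ref{central} and dominated convergence give
\[
\bigl\|\mcS_\delta D_a(G)-\delta^{-1}(\Psi^\delta_\eps G-G)\,d^a\bigr\|_p\to0\,.
\]

In \eqref{word}, we first replace each $D_a(\phi_k)$ by $\mcS_\delta D_a(\phi_k)$, using \eqref{smooth}. We then make the two replacements just described. All remaining factors other than $d^a$ lie in $\mathfrak B$, so the $p$ factors $d^a$ can be collected into $d$ at a cost $o(1)$. We take the limit along $\mathcal U$ and remove the truncation. This yields
\[
|\tr(y_1^\delta\cdots y_p^\delta)-\mathcal E|\le C\delta^\theta\,,
\]
where the superscript means that each $\pi_k$ is replaced by $\pi_k^\delta:=(\varphi_k(\delta)-\varphi_k(0))/\delta$.

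Taking all letters equal shows that $\pi_k^\delta$ is bounded in every $L^p(\mcM)$, $p<\infty$. It converges to $\pi_k$ in $L^2(\mcM)$, and hence in all these spaces. Thus $\tr(y_1\cdots y_p)=\mathcal E$.

It follows that the commutator of any two letters has $L^2$ norm zero. The operators affiliated with $\mcM$ form an algebra that contains the resolvents of the self-adjoint letters, so these resolvents commute as well. The mixed moments determine the joint law, since the unbounded letters are Gaussian.
\end{proof}

\subsection{Truncation and uniqueness}
By Proposition \ref{data}, there is a trace-preserving embedding $J:L^\infty(\mathbf P)\to\mcM$ that maps the classical initial data to $(\varphi_k(0),\pi_k)_k$. Put
\[
j_t'(F):=J(F(u_t))\,.
\]
Since $\mathbf P$ is invariant, $j_t'$ is also a trace-preserving embedding of $L^\infty(\nu)$.

\begin{proposition}\label{unique}
We have $j_t=j_t'$ for all $t\in\R$.
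\end{proposition}

\begin{proof}
We first note that, for self-adjoint $A,B\in L^2(\mcM)$ and Lipschitz $G:\R\to\R$,
\begin{equation}\label{Lip}
\|G(A)-G(B)\|_2\le\operatorname{Lip}(G)\,\|A-B\|_2\,.
\end{equation}
Indeed, $\tr(\mathbf 1_U(A)\mathbf 1_V(B))\ge0$ defines a probability measure on $\R^2$. The two squared norms in \eqref{Lip} are the integrals of $|G(x)-G(y)|^2$ and $|x-y|^2$ against it.

Let $[x]_R$ be the point of $[-R,R]$ nearest to $x$. Set
\[
G_N(x):=[x]_R^3-3c_Nx\,,\qquad R:=C_0\log N\,.
\]
Under $\nu_0$, the variable $P_Nu(x)$ is Gaussian with variance $O(\log N)$. For $C_0$ large, Proposition \ref{classical} (i) therefore gives
\begin{equation}\label{trunc}
\wick{u^3}=G_N(P_Nu)+\mathcal R_N\,,\qquad\|\mathcal R_N\|_{L^2(\nu;H^{-1})}\le CN^{-\theta}\,.
\end{equation}
Moreover, $\operatorname{Lip}(G_N)\le C\log^2N$.

It suffices to consider $t\ge0$. We let $j_t-j_t'$ act on distribution-valued functions coefficient by coefficient, and put $\mathsf A:=(m^2-\Delta)^{1/2}$. By Propositions \ref{equation} and \ref{classical} (iii), the two fields solve the same equation with the same initial data. Hence
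\begin{equation}\label{Duhamel}
(j_t-j_t')u=-\lambda\int_0^t\dd t'\,\frac{\sin((t-t')\mathsf A)}{\mathsf A}\,(j_{t'}-j_{t'}')\,\wick{u^3}\,.
\end{equation}
Let $y(t)$ be the norm of the left-hand side in $L^2(\mcM)\otimes L^2(\Lambda)$. The multiplier in \eqref{Duhamel} is bounded from $H^{-1}$ to $L^2$, so $y(t)\le Ct$. On $L^2$, its norm is at most $t-t'$.

We insert \eqref{trunc} in \eqref{Duhamel}. For $\mathcal R_N$, we use that both embeddings are isometric. For $G_N(P_Nu)$, we use \eqref{Lip} at each point $x$. For $t\le1$, this gives
\[
y(t)\le CN^{-\theta}+C_1^2\log^2N\int_0^t\dd t'\,(t-t')\,y(t')\,.
\]
By iteration,
\[
y(t)\le CN^{-\theta}\cosh(C_1t\log N)\le CN^{C_1t-\theta}\,.
\]
Letting $N\to\infty$, we find that $y=0$ on $[0,t_*]$, where $t_*:=\min(1,\theta/(2C_1))$.

The variables $u(f_k)$ generate $L^\infty(\nu)$, so $j_t=j_t'$ on $[0,t_*]$. The integral in \eqref{Duhamel} then starts at $t_*$. The constants do not depend on time, so we can repeat the argument on successive intervals of length $t_*$.
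\end{proof}

\subsection{Conclusion of the proofs}
\begin{proof}[Proof of Theorem \ref{dynamic}]
By Proposition \ref{unique},
\[
\lim_{\mathcal U}\rho_\eps\bigl(\Psi_\eps^{t_1}F_1\cdots\Psi_\eps^{t_n}F_n\bigr)=\tr\bigl(j'_{t_1}(F_1)\cdots j'_{t_n}(F_n)\bigr)=\E_{\mathbf P}\prod_{i=1}^nF_i(u_{t_i})\,.
\]
Suppose that $t_\eps\to t$ along $\mathcal U$. If $F$ is Lipschitz, Lemma \ref{sumrules} (i) gives
\[
\|(\Psi_\eps^{t_\eps}F-\Psi^t_\eps F)\,d^{1/2}\|_2\le C_F(|t_\eps-t|+\eps)\,.
\]
By Theorem \ref{static} and approximation, the left-hand side tends to zero for every bounded continuous cylinder function. The two families then define the same element of $\mcM$. Hence the limit above is unchanged if the times depend on $\eps$ and converge along $\mathcal U$. Since $\mathcal U$ is arbitrary, the convergence is locally uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
Take $F=\phi_k$ and $G=\phi_l$. By \eqref{m0} and Proposition \ref{unique}, the Fourier transform of $\mfm^0_{F,G}$ is $\mathcal C$, whatever the choice of $\mathcal U$. Thus the tight family $\mfm_{F,G}$ converges weakly to $\mfm^0_{F,G}$. This gives the first limit.

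The KMS condition reads $\rho_\eps((\Psi^t_\eps G)F)=\int\e^{\ii t\omega-\eps\omega}\dd\mfm_{F,G}$. Therefore
\[
\frac\ii\eps\,\rho_\eps\bigl([\Psi^t_\eps G,F]\bigr)=-\ii\int\omega\,\e^{\ii t\omega}\,\dd\mfn_{F,G}\,.
\]
By Lemma \ref{sumrules} (ii) and the Cauchy--Schwarz inequality, we have $\int\omega^2\dd|\mfn_{F,G}|\le1$. Hence the measures $\omega\,\dd\mfn_{F,G}$ are tight and converge weakly to $\omega\,\dd\mfm^0_{F,G}$. The right-hand side therefore converges to $-\mathcal C'(t)$, locally uniformly in $t$.
\end{proof}

\end{document}
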